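\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}

\newcommand{\bsq}{{\vrule height .9ex width .8ex depth -.1ex }}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sF}{{\mathcal F}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\large\bf On the Density of Asymmetric Coverings and Tur\'an Systems}
\bigskip

{\bf Abstract}
\end{center}

Let $D(n,R)$ be the least size of an asymmetric binary covering code of length $n$ and radius $R$, and let $t(s,r)$ be the limiting density of the smallest Tur\'an $(n,s,r)$-systems. We show that $\binom{r+R}{R}t(r+R,r)$ tends to a limit $\mu_R$ as $r\to\infty$, that $\mu_1<1.804$, and that $\mu_R\le(1+o(1))\ln R$ as $R\to\infty$. The best previous bounds were $4$ and $(1+o(1))R\ln R$. It follows that $D(n,R)$, and the covering numbers $C(n,k,k-R)$ with $n-k$ large, are asymptotically within a factor $\mu_R$ of the counting bounds. In particular $D(n,1)<3.61\cdot 2^n/n$ for all large $n$. Whether $\mu_R=1$ remains open.

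\section{Introduction}

A family of subsets (``blocks'') of an $n$-set is an {\em asymmetric covering} of radius $R$ if every subset of the $n$-set can be obtained from a block by deleting at most $R$ points. We write $D(n,R)$ for the least possible number of blocks. Applegate, Rains and Sloane \cite{ARS} determined $D(n,1)$ for $n\le 8$, and solved the linear programming relaxation of the problem, whose value is asymptotic to $2^{n+1}/n$. Further short codes are given in \cite{OS}. For fixed $R$, Cooper, Ellis and Kahng \cite{CEK} showed that $D(n,R)$ has the same order of magnitude as its sphere-covering lower bound, which is $(1+o(1))\,2^{n+R}R!/n^R$. Ellis \cite{Ell} singled out the constant for $R=1$ as the main open question. The present paper is concerned with these constants.

As in \cite{ARS}, upper bounds come from covering designs, or equivalently from their complements. A {\em Tur\'an $(n,s,r)$-system} is a family of $r$-subsets of an $n$-set such that every $s$-subset contains a member of the family. Its least size is $T(n,s,r)$. The ratio $T(n,s,r)/\binom nr$ is nondecreasing for $n\ge s$ \cite{KNS}, and its limit is denoted by $t(s,r)$. Counting shows that
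$$
\mu_R(r)=\binom{r+R}{R}\,t(r+R,r)
$$
is at least $1$. Put $\overline\mu_R=\limsup_{r\to\infty}\mu_R(r)$. Pikhurko \cite[Theorem 1.2]{Pik} proved that $\overline\mu_R$ is finite for every $R$, disproving a conjecture of de Caen. His bounds give $\overline\mu_1\le4.911$, and $\overline\mu_R\le(1+o(1))R\ln R$ as $R\to\infty$. Recently Gao, Kuang, Pikhurko and Wang \cite{GKPW} obtained $\overline\mu_1\le4$ and $\overline\mu_2\le8$, and deduced that $D(n,1)\le(8+o(1))2^n/n$. These are the best earlier bounds known to us.

In Section 3 we show that $\mu_R=\lim_{r\to\infty}\mu_R(r)$ exists. In Sections 4 and 5 we prove that
\begin{equation}\label{main}
\mu_1<1.804,\qquad\qquad \mu_R\le\ln R+\ln\ln R+1+o(1)\quad(R\to\infty).
\end{equation}
The bounds for small $R$ are shown in Table \ref{T1}. Section 6 gives the consequences for $D(n,R)$ and for covering numbers. One would like to know whether $\mu_R=1$, a question asked in \cite{Pik} for $R=1$. We have not been able to decide this.

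\begin{table}[htb]
\caption{Upper bounds on $\mu_R$. The earlier bounds are from \cite{GKPW} for $R\le2$ and from \cite{Pik} for $R\ge3$. The last column gives the parameters used in Theorems \ref{thOne} and \ref{thR}.}
$$
\begin{array}{|c|cc|c|}\hline
R&\mbox{earlier}&\mbox{new}&(\lambda,\kappa)\\ \hline
1&4&1.804&(4,\ 5)\\
2&8&3.42&(2.2,\ 8)\\
3&14.04&3.87&(2.7,\ 13.3)\\
4&19.12&4.21&(3,\ 18)\\
5&24.44&4.47&(3.3,\ 23.7)\\
R\to\infty&(1+o(1))R\ln R&(1+o(1))\ln R&\\ \hline
\end{array}
$$
\label{T1}
\end{table}

Two ideas are involved. First, we attach random vectors to the points, and single out in each $(r+R)$-set the points that take part in no linear dependency. This reduces the problem for large $r$ to the same problem on a few points, where good systems are known. Second, we arrange that the sets missed by a first random family are clustered, so that a second family can be aimed at them with little waste. This is what replaces $R\ln R$ by its logarithm.

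The few sets still missed are covered by the recursion of \cite{Pik}, which goes back to \cite{CEK} and \cite{KSV}. Random vectors over a finite field were used for other Tur\'an problems by Ellis, Ivan and Leader \cite{EIL}. The construction closest to ours is that of Pikhurko, Yang and Zhu \cite[Section 3]{PYZ}, who use the Poisson law for the number of zeros of a random dependency in order to put {\em few} $r$-sets in each $(r+1)$-set. Restricting a later random round to sets compatible with an earlier one is the principle of R\"odl's method \cite{Rod}; a version for random vectors is applied to a different problem in \cite{Pej}.

\subsection*{Notation}
The ground set is $[n]=\{1,\ldots,n\}$, with its usual order. The radius $R\ge1$ is fixed, $s=r+R$, and $n\ge s$. The letters $S$ and $X$ denote an $r$-subset and an $s$-subset of $[n]$. A family {\em misses} $X$ if no member of it is contained in $X$. Unless stated otherwise, limits are taken as $r\to\infty$ and are uniform in $n$, $S$ and $X$.

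By a {\em random $j$-system} we mean a smallest Tur\'an $(n,j+R,j)$-system to which a uniformly random permutation of $[n]$ has been applied. It contains any given $j$-set with probability at most $t(j+R,j)$. For $j=0$ it is $\{\emptyset\}$, and $t(R,0)=1$.

\section{Completing a partial covering}

We begin with a well-known inequality.

\begin{lemma}\label{Lmono}
$t(j+R,j)$ is a nonincreasing function of $j$.
\end{lemma}

\paragraph{Proof.}
Take the $(j+1)$-sets whose first $j$ points form a member of a random $j$-system. They form a Tur\'an $(n,j+1+R,j+1)$-system of expected density at most $t(j+R,j)$.~~~$\bsq$

\medskip
A {\em scheme} assigns to each $r$ in some infinite set of integers, and each $n\ge s$, a random family $\sA$ of $r$-subsets of $[n]$. It is {\em full} if it is defined for all large $r$. It has {\em cost} $\gamma$ and {\em defect} $\delta$ if
$$
\binom sR\,\PP(S\in\sA)\le\gamma+o(1),\qquad \PP(\sA\mbox{ misses }X)\le\delta+o(1).
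$$
The next lemma is the recursion of \cite{Pik}, stated for an arbitrary scheme.

\begin{lemma}\label{Lcomp}
Suppose there is a scheme with cost $\gamma$ and defect $\delta$, where $0<\delta<1$. If the scheme is full, or if $\lim_{r\to\infty}\mu_R(r)$ exists, then
$$
\overline\mu_R\le\frac{\gamma}{\bigl(1-\delta^{1/(R+1)}\bigr)^{R+1}}~.
$$
\end{lemma}

\paragraph{Proof.}
Let $r=r_1+R+r_2$, where the scheme is defined at $r_1$. Let $\sA$ be its family of $r_1$-sets, and let $\sB$ be an independent random $r_2$-system. Take every $r$-set such that either

(a) its first $r_1$ points form a member of $\sA$, or

(b) its first $r_1+R$ points are missed by $\sA$, and its last $r_2$ points form a member of $\sB$.

\noindent
This is a Tur\'an $(n,s,r)$-system. For split $X$ into the set $X_1$ of its first $r_1+R$ points and the set $X_2$ of its last $r_2+R$ points. If $X_1$ contains some $A\in\sA$, then $A\cup X_2$ satisfies (a). Otherwise choose $B\in\sB$ with $B\subseteq X_2$; then $X_1\cup B$ satisfies (b). Taking expectations, we find that as $r_1\to\infty$
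\begin{equation}\label{rec}
t(r+R,r)\le(\gamma+o(1))\binom{r_1+R}{R}^{-1}+(\delta+o(1))\,t(r_2+R,r_2)~.
\end{equation}

Put $\beta=\delta^{1/(R+1)}$. If the scheme is full, let $r$ be any large integer and $r_1=\lfloor(1-\beta)r\rfloor$. Otherwise let $r_1$ run through the values for which the scheme is defined, and let $r=\lceil r_1/(1-\beta)\rceil$. In both cases $r_1\sim(1-\beta)r$ and $r_2\sim\beta r$, and the upper limit of $\mu_R(r)$ over the values of $r$ used is $\overline\mu_R$. Multiplying (\ref{rec}) by $\binom{r+R}{R}$ gives
$$
\overline\mu_R\le\gamma(1-\beta)^{-R}+\delta\beta^{-R}\,\overline\mu_R=\gamma(1-\beta)^{-R}+\beta\,\overline\mu_R~.
$$
Since $\overline\mu_R$ is finite, the result follows.~~~$\bsq$

\medskip
Adding random $r$-sets to a scheme, at an extra cost of $\kappa$, multiplies its defect by $e^{-\kappa}$. We can do this more cheaply if we can recognize $r$-sets that lie only in missed sets.

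\begin{lemma}\label{Lsecond}
Consider a scheme $\sA$ of cost $\gamma$. Suppose that on the same probability space there are a random family $\sF$ of $r$-sets, called {\em free} sets, and an event $U_X$ for each $X$, such that for some constants $a,u\in(0,1]$:

{\rm(i)} $\PP(U_X)\to u$, and the probability that $\sA$ misses $X$ but $U_X$ fails tends to $0$;

{\rm(ii)} $\PP(S\in\sF)\to au$;

{\rm(iii)} given $U_X$, the proportion of $r$-subsets of $X$ that are free tends to $a$ in probability.

\noindent
Then for every $\kappa>0$ there is a scheme with cost $\gamma+\kappa u$ and defect $ue^{-\kappa}$.
\end{lemma}

\paragraph{Proof.}
Add each free set to $\sA$ independently with probability $\rho=\kappa/(a\binom sR)$, which is less than $1$ for large $r$. By (ii) the cost increases by $\kappa u$. If $X$ has $f$ free subsets, none of them is added with probability $(1-\rho)^f$. Given $U_X$, this tends to $e^{-\kappa}$ in probability, by (iii). The bound on the defect now follows from (i).~~~$\bsq$

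\section{Coverings from linear dependencies}

Let $q$ be a prime and $1\le d<r$. Assign to the points $x\in[n]$ independent uniformly random vectors $v_x\in\FF_q^{\,s-d}$. For $Y\subseteq[n]$ let
$$
L(Y)=\Bigl\{c\in\FF_q^{\,Y}:\ \sum_{x\in Y}c_xv_x=0\Bigr\}
$$
be the space of dependencies on $Y$. Call $x\in Y$ {\em idle} in $Y$ if $c_x=0$ for all $c\in L(Y)$, and let $I(Y)$ be the set of idle points. (They are the coloops of the matroid on $Y$.) For $0\le j\le r$ let $\sB_j$ be a random $j$-system, independent of the vectors. Our family is
\begin{equation}\label{defA}
\sA=\bigl\{S:\ \dim L(S)=d\ \mbox{ and }\ I(S)\in\sB_{|I(S)|}\bigr\}~.
\end{equation}

\begin{lemma}\label{Lhit}
If $\dim L(X)=d$ and $|I(X)|\ge R$, then $X$ contains a member of $\sA$.
\end{lemma}

\paragraph{Proof.}
Let $j=|I(X)|-R$. The set $I(X)$ contains some $J\in\sB_j$. Delete from $X$ the $R$ points of $I(X)\setminus J$, and call the result $S$. Every dependency on $X$ vanishes at the deleted points, so restriction to $S$ is an isomorphism from $L(X)$ onto $L(S)$. Hence $\dim L(S)=d$ and $I(S)=J$.~~~$\bsq$

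\medskip
We need two facts about random matrices over $\FF_q$.

(A) If $m\le y$, a uniformly random $m\times y$ matrix has rank less than $m$ with probability at most $\sum_{i=0}^{m-1}q^{i-y}<q^{m-y}$.

(B) Let $|Y|=y$, and condition on $\dim L(Y)=m$. The law of $L(Y)$ is invariant under all invertible linear maps of $\FF_q^{\,Y}$, so $L(Y)$ is a uniformly random $m$-dimensional subspace. A random ordered basis of it therefore forms the rows of a uniformly random $m\times y$ matrix of rank $m$. Let $w_x\in\FF_q^{\,m}$, $x\in Y$, be the columns of this matrix. By (A), their joint law is within $q^{m-y}$, in total variation, of that of independent uniform vectors. A point $x$ is idle exactly when $w_x=0$. So the law of $|I(Y)|$ is within $q^{m-y}$ of the binomial law with parameters $y$ and $q^{-m}$.

For $\lambda>0$ define
\begin{equation}\label{defPhi}
\Phi_R(\lambda)=\frac{\lambda^R}{R!}\sum_{j\ge0}e^{-\lambda}\frac{\lambda^j}{j!}\,t(j+R,j)
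=\sum_{k\ge R}e^{-\lambda}\frac{\lambda^k}{k!}\,\mu_R(k-R)~,
\end{equation}
and put $\eta(q)=\prod_{i\ge1}(1-q^{-i})$. Note that $\eta(q)\to1$ as $q\to\infty$.

\begin{lemma}\label{Llin}
Suppose $q$ and $d$ are chosen, for infinitely many $r$, so that $sq^{-d}\to\lambda>0$ and $\eta(q)\to\eta$. Then $\PP(\dim L(X)=d)\to1$, the law of $|I(X)|$ tends to the Poisson law with mean $\lambda$, and the scheme {\rm(\ref{defA})} has cost $\Phi_R(\lambda)/\eta$.
\end{lemma}

\paragraph{Proof.}
We have $q^{-d}\to0$ and $q^{d-r}\to0$. The space $L(X)$ has dimension $d$ exactly when the vectors $v_x$, $x\in X$, span $\FF_q^{\,s-d}$. By (A) this fails with probability less than $q^{-d}$. The statement about $|I(X)|$ follows from (B).

The number of $d$-dimensional subspaces of $\FF_q^{\,S}$ is
$$
\prod_{i=1}^d\frac{q^{r-d+i}-1}{q^i-1}\le\frac{q^{d(r-d)}}{\eta(q)}~,
$$
and each of them lies in $L(S)$ with probability $q^{-d(s-d)}$. Therefore
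$$
\binom sR\,\PP(\dim L(S)=d)\le\binom sR\frac{q^{-dR}}{\eta(q)}\to\frac{\lambda^R}{R!\,\eta}~.
$$
Given $\dim L(S)=d$, the law of $|I(S)|$ tends to the Poisson law with mean $\lambda$, again by (B). Given the vectors, if $|I(S)|=j$ then $I(S)\in\sB_j$ with probability at most $t(j+R,j)\le1$. Combining these estimates gives the cost.~~~$\bsq$

\begin{theorem}\label{thLim}
For every $R\ge1$ the limit $\mu_R=\lim_{r\to\infty}\binom{r+R}{R}t(r+R,r)$ exists.
\end{theorem}

\paragraph{Proof.}
Fix $\lambda>0$. Take $d=1$, and let $q$ be the least prime exceeding $s/\lambda$. By the prime number theorem $s/q\to\lambda$. Lemmas \ref{Lhit} and \ref{Llin} give a full scheme with cost $\Phi_R(\lambda)$ and defect $\delta_\lambda=\sum_{k<R}e^{-\lambda}\lambda^k/k!$. Since $\delta_\lambda\to0$ as $\lambda\to\infty$, Lemma \ref{Lcomp} shows that
\begin{equation}\label{limPhi}
\overline\mu_R\le\liminf_{\lambda\to\infty}\Phi_R(\lambda)~.
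\end{equation}

Now let $m\to\infty$ through values for which $\mu_R(m)$ tends to $\liminf_{r\to\infty}\mu_R(r)$, and put $\lambda=m+m^{2/3}$. By Chebyshev's inequality, a Poisson variable $k$ with mean $\lambda$ satisfies $m\le k-R\le m+2m^{2/3}$ with probability $1-o(1)$. For such $k$, Lemma \ref{Lmono} gives
$$
\mu_R(k-R)\le\binom kR\,t(m+R,m)=(1+o(1))\,\mu_R(m)~.
$$
The remaining $k$ contribute $o(1)$ to the last sum in (\ref{defPhi}), because the sequence $\mu_R(j)$ is bounded. Thus $\Phi_R(\lambda)\le\mu_R(m)+o(1)$, and (\ref{limPhi}) shows that the upper and lower limits agree.~~~$\bsq$

\section{A new bound for radius $1$}

In this section $R=1$. We use the same family (\ref{defA}), but now with $q$ fixed and $d$ large. The advantage is that the sets with no idle point can then be reached by Lemma \ref{Lsecond}.

\begin{theorem}\label{thOne}
For all $\lambda,\kappa>0$,
\begin{equation}\label{eqOne}
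\mu_1\le\frac{\Phi_1(\lambda)+\kappa e^{-\lambda}}{\bigl(1-e^{-(\lambda+\kappa)/2}\bigr)^2}~.
\end{equation}
In particular $\mu_1<1.804$.
\end{theorem}

\paragraph{Proof.}
Fix a prime $q$, let $d\to\infty$, and take $s=r+1=\lceil\lambda q^d\rceil$. By Lemma \ref{Llin} the scheme (\ref{defA}) has cost $\Phi_1(\lambda)/\eta(q)$. Let $U_X$ be the event that $\dim L(X)=d$ and $I(X)=\emptyset$. Call $S$ free if $\dim L(S)=d-1$ and $I(S)=\emptyset$. We check the hypotheses of Lemma \ref{Lsecond}, with
$$
u=e^{-\lambda},\qquad a=e^{-(q-1)\lambda}~.
$$

Hypothesis (i) follows from Lemmas \ref{Lhit} and \ref{Llin}.

By (A), $\dim L(S)=d-1$ except with probability at most $q^{1-d}$. Since $rq^{1-d}\to q\lambda$, (B) shows that $S$ is free with probability tending to $e^{-q\lambda}=au$. This is (ii).

For (iii), condition on $U_X$, and let $w_x\in\FF_q^{\,d}$, $x\in X$, be the columns described in (B). They are all nonzero. Since $\PP(U_X)$ is bounded away from $0$, their joint law is within $o(1)$ of that of independent uniform nonzero vectors. The dependencies on $X$ are the vectors $(b\cdot w_x)_{x\in X}$ with $b\in\FF_q^{\,d}$, and those on $X\setminus\{y\}$ correspond to the $b$ with $b\cdot w_y=0$. So $\dim L(X\setminus\{y\})=d-1$, and a point $x$ is idle in $X\setminus\{y\}$ exactly when $w_x$ is a multiple of $w_y$. Hence $X\setminus\{y\}$ is free if and only if no other column defines the same projective point as $w_y$.

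There are $h=(q^d-1)/(q-1)$ projective points, and $s/h\to(q-1)\lambda$. When $s$ balls are thrown independently into $h$ boxes, a given ball is alone with probability $(1-1/h)^{s-1}\to a$. Two given balls are both alone with probability $(1-1/h)(1-2/h)^{s-2}\to a^2$. Chebyshev's inequality now gives (iii).

We obtain a scheme with cost $\Phi_1(\lambda)/\eta(q)+\kappa e^{-\lambda}$ and defect $e^{-\lambda-\kappa}$. It is not full, but Lemma \ref{Lcomp} applies because of Theorem \ref{thLim}. Letting $q\to\infty$ proves (\ref{eqOne}).

To estimate $\Phi_1$ we use $t(1,0)=t(2,1)=1$ and the classical bounds
\begin{equation}\label{small}
t(4,3)\le\frac49,\qquad t(2m+1,2m)\le\frac14+\frac1{4^m}\quad(m\ge1)~.
\end{equation}
The first is Tur\'an's. The second is due to Giraud \cite{Gir} for $m=2$, and to de Caen, Kreher and Wiseman \cite{CKW} in general. Both constructions are recalled below. With Lemma \ref{Lmono} they give
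$$
\begin{array}{c|ccccccc}
j&0&1&2&3&4,5&6,7&\ge8\\ \hline
t(j+1,j)\le&1&1&1/2&4/9&5/16&17/64&65/256
\end{array}
$$
Take $\lambda=4$ and $\kappa=5$. Since $\sum_{j\ge8}4^j/j!<2.792$, the sum $\sum_j4^jt(j+1,j)/j!$ is at most
$$
1+4+\frac82+\frac{32}3\cdot\frac49+\Bigl(\frac{32}3+\frac{128}{15}\Bigr)\frac5{16}
+\Bigl(\frac{256}{45}+\frac{1024}{315}\Bigr)\frac{17}{64}+2.792\cdot\frac{65}{256}<22.825~.
$$
Therefore
$$
\mu_1\le\frac{(4\cdot22.825+5)\,e^{-4}}{(1-e^{-4.5})^2}=1.8036\ldots~.~~~\bsq
$$

\paragraph{Remark.}
For the first bound in (\ref{small}), color the points at random with the residues modulo $3$, and take the triples with colors $\{i,i,i\}$ or $\{i,i,i+1\}$. Every $4$-set contains one, and the expected density is $12/27$.

For the second, color the points red or blue at random, and join each red point to each blue point with probability $1/2$. Take the $2m$-sets that have an even number of points of each color and span an even number of edges. The expected density is $2\cdot4^{-m}+\frac12(\frac12-2\cdot4^{-m})=\frac14+4^{-m}$. In a $(2m+1)$-set spanning $E$ edges, one color occurs an odd number $\ell$ of times. The $\ell$ sets obtained by deleting one point of that color span $(\ell-1)E$ edges in all. This total is even, so one of these sets spans an even number of edges and has been taken.

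\section{A logarithmic bound for general radius}

For general $R$ we begin instead with a union of large complete hypergraphs.

\begin{theorem}\label{thR}
For all $R\ge1$ and $\lambda,\kappa>0$,
\begin{equation}\label{eqR}
\mu_R\le\frac{\lambda+\kappa e^{-\lambda}}{\bigl(1-e^{-(\lambda+\kappa)/(R+1)}\bigr)^{R+1}}~.
\end{equation}
In particular $\mu_R\le\ln R+\ln\ln R+1+o(1)$ as $R\to\infty$.
\end{theorem}

\paragraph{Proof.}
Fix $0<p<1$, and let $Z$ be a random subset of $[n]$ containing each point independently with probability $p$. Put
$$
\pi=\PP(|X\setminus Z|\le R)=\sum_{j=0}^R\binom sj(1-p)^jp^{s-j}\sim\binom sR(1-p)^Rp^{\,r}~.
$$
Then $\pi\to0$, and the same calculation for an $r$-set gives
\begin{equation}\label{piS}
\PP(|S\setminus Z|\le R)\sim p^{-R}\pi~.
\end{equation}
Let $Z_1,\ldots,Z_N$ be independent copies of $Z$, where $N=\lfloor\lambda/\pi\rfloor$. Let $\sA$ consist of all $r$-sets that lie in some $Z_i$. Since $\PP(S\in\sA)\le Np^r$, this scheme has cost $\lambda(1-p)^{-R}$.

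Let $U_X$ be the event that $\sA$ misses $X$, that is, that $|X\setminus Z_i|>R$ for all $i$. Call $S$ free if $|S\setminus Z_i|>R$ for all $i$. We apply Lemma \ref{Lsecond} with
$$
u=e^{-\lambda},\qquad a=\exp\bigl(-\lambda(p^{-R}-1)\bigr)~.
$$
Hypothesis (i) holds because $\PP(U_X)=(1-\pi)^N\to e^{-\lambda}$. By (\ref{piS}), $S$ is free with probability tending to $\exp(-\lambda p^{-R})=au$, which is (ii).

If a subset $S$ of $X$ is free then $U_X$ occurs. Hence $\PP(S\in\sF\mid U_X)\to a$. Next let $S=X\setminus K$ and $S'=X\setminus K'$, where $K$ and $K'$ are disjoint $R$-subsets of $X$. We claim that
\begin{equation}\label{both}
\PP\bigl(|S\setminus Z|\le R\ \mbox{ and }\ |S'\setminus Z|\le R\bigr)=(1+o(1))\,\pi~.
\end{equation}
The event holds whenever $W=X\setminus Z$ has at most $R$ points, and this has probability $\pi$. Suppose it holds with $|W|=R+j$, where $j\ge1$. Then $W$ has at least $j$ points in each of $K$ and $K'$. So $j\le R$, and $W$ has at most $R-j\le R-1$ points outside $K\cup K'$. There are $O(s^{R-1})$ such sets $W$, and each occurs with probability at most $p^{s-2R}$. Their total probability is $o(\pi)$, which proves (\ref{both}).

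From (\ref{piS}) and (\ref{both}),
$$
\PP(S,S'\in\sF)=\bigl(1-(2p^{-R}-1+o(1))\pi\bigr)^N\to\exp\bigl(-\lambda(2p^{-R}-1)\bigr)=a^2u~,
$$
so that $\PP(S,S'\in\sF\mid U_X)\to a^2$. All but a proportion $o(1)$ of the pairs of $R$-subsets of $X$ are disjoint. Thus, given $U_X$, the proportion of free $r$-subsets of $X$ has mean tending to $a$ and variance tending to $0$. This gives (iii).

We obtain a scheme with cost $\lambda(1-p)^{-R}+\kappa e^{-\lambda}$ and defect $e^{-\lambda-\kappa}$. Applying Lemma \ref{Lcomp} and then letting $p\to0$ proves (\ref{eqR}).

Finally, for large $R$ take $\kappa=(R+1)(\ln R+2\ln\ln R)$ and $\lambda=\ln\kappa$. The numerator in (\ref{eqR}) is then $\ln\kappa+1=\ln R+\ln\ln R+1+o(1)$, and the denominator is at least $1-(R+1)/(R\ln^2R)$.~~~$\bsq$

\medskip
The entries for $2\le R\le5$ in Table \ref{T1} are obtained by substituting the listed parameters in (\ref{eqR}).

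\section{New bounds for asymmetric coverings and covering numbers}

Let $C(n,k,t)$ be the least number of $k$-subsets of an $n$-set needed to cover all its $t$-subsets. Counting gives $C(n,k,t)\ge\binom nt/\binom kt$.

\begin{coro}\label{corC}
Let $R$ be fixed. As $n-k\to\infty$, uniformly in $k\ge R$,
$$
C(n,k,k-R)\le(\mu_R+o(1))\binom n{k-R}\Big/\binom kR~.
$$
In particular $C(n,k,k-1)<1.804\binom n{k-1}/k$ whenever $n-k$ is sufficiently large.
\end{coro}

\paragraph{Proof.}
Put $r=n-k$. Taking complements, we have
$$
C(n,k,k-R)=T(n,r+R,r)\le\mu_R(r)\binom nr\Big/\binom{r+R}R=\mu_R(r)\binom n{k-R}\Big/\binom kR~.~~~\bsq
$$

The passage to asymmetric coverings is the one given in \cite[Section 2]{GKPW}.

\begin{coro}\label{corD}
Let $R$ be fixed. As $n\to\infty$,
$$
D(n,R)\le(\mu_R+o(1))\,\frac{2^{n+R}R!}{n^R}~,
$$
where $\mu_R$ satisfies {\rm(\ref{main})}. In particular $D(n,1)<3.61\cdot2^n/n$ for all large $n$.
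\end{coro}

\paragraph{Proof.}
For each $r$ with $0\le r\le n-R$, take as blocks the complements of the members of a smallest Tur\'an $(n,r+R,r)$-system. A set whose complement has $r+R$ points is obtained from one of these blocks by deleting $R$ points. A set whose complement has fewer than $R$ points is covered by the block $[n]$, which arises from $r=0$. Hence
$$
D(n,R)\le\sum_{r=0}^{n-R}\mu_R(r)\,\frac{\binom nr}{\binom{r+R}R}
=\binom{n+R}R^{-1}\,\sum_{r=0}^{n-R}\mu_R(r)\binom{n+R}{r+R}~.
$$
Since $\mu_R(r)\to\mu_R$, the last sum is at most $(\mu_R+o(1))2^{n+R}$.~~~$\bsq$

\paragraph{Remark.}
If $\mu_R=1$, both corollaries would be asymptotically sharp. We have neither proved nor disproved this for any $R$, and we do not know whether $\mu_R$ is bounded as $R\to\infty$. By Theorem \ref{thLim} it would be enough to find nearly perfect Tur\'an systems for infinitely many $r$, however sparse these values may be. For $R=1$ most of the remaining gap comes from the term $\Phi_1(4)$, for which our estimate is about $1.672$. Any improvement to the small densities tabulated in Section 4 would lower the constant $1.804$.

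\end{document}
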